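\documentclass[11pt,a4paper,fleqn]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{GP}{Groupoid Problem}
\newtheorem*{LP}{Lattice Problem}
\theoremstyle{remark}
\newtheorem*{rmks*}{Remarks}
\newtheorem*{cmts*}{Comments}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\GU}{U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
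\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Almost Representations of Higher-Rank Groupoids and Lattices%
\footnote{\emph{MSC2020:} Primary 22A22, 22E40; Secondary 37A20, 39B82.
\emph{Keywords:} Transformation groupoid, almost representation, Ulam stability, lattice, central extension.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an almost representation theorem for the groupoids of irreducible probability-preserving actions of semisimple groups of rank at least two. Every finite-dimensional almost representation is close to a representation of one fixed central extension, with a linear estimate that is independent of the dimension. It follows that an irreducible higher-rank lattice is Ulam stable whenever the ambient group has no Hermitian factor, and in general exactly when the kernel of its Deligne extension has finite image in the profinite completion. The same criterion governs flexible uniform stability in the Hilbert--Schmidt norm. Flexible uniform stability in permutations holds for all these lattices.
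\end{abstract}

\section{Introduction}\label{sec:intro}

A continuous operator-valued map on a compact group that is multiplicative up to a uniformly small error lies near a representation. This theorem of de~la~Harpe and Karoubi \cite{dlHK77} was extended to amenable groups by Kazhdan \cite{Kaz82}, in the unitary case, and to proper groupoids by Trentinaglia \cite{Tre24}. All three proofs rest on averaging. Some hypothesis is needed, since Kazhdan also showed that the conclusion fails for surface groups. One would like to know what remains true when no invariant average is available, and two questions stand out.

\begin{GP}
Is there an almost representation theorem, with constants independent of the dimension, for the basic nonamenable groupoids of rigidity theory, those defined by actions of semisimple groups of higher rank?
\end{GP}

\begin{LP}
Which irreducible lattices $\Gamma$ in such groups are \emph{Ulam stable}? This means that for every $\delta>0$ there is $r>0$ such that, whatever $n$ may be, each map $\varphi:\Gamma\to\GU(n)$ with $\sup\norm{\varphi(\gamma\gamma')-\varphi(\gamma)\varphi(\gamma')}\le r$ is uniformly within $\delta$ of a unitary representation, in the operator norm.
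\end{LP}

The second problem is the transitive case of the first, and it is the one with a history. It is a nonlinear counterpart of the theorems of Burger and Monod on second bounded cohomology \cite{BM02}; see \cite{Mon06}. Burger, Ozawa and Thom \cite{BOT13} proved that $\SL_d(\Z)$, $d\ge3$, and its $S$-arithmetic analogues are Ulam stable. They used bounded generation by unipotent subgroups, which is unavailable for cocompact lattices. Glebsky, Lubotzky, Monod and Rangarajan \cite{GLMR23} then developed an asymptotic cohomology theory and obtained stability of unitary almost representations, for submultiplicative norms, under a hypothesis on the bounded cohomology of parabolic subgroups. They verify it for higher-rank simple groups over $\C$ and over nonarchimedean fields, and for many real groups. To our knowledge, the cases left open include the cocompact lattices of $\SL_3(\R)$, of products of rank-one Lie groups, and of groups of Hermitian type. Less is known for distances that are not submultiplicative, where one must allow a small change of dimension and speaks of \emph{flexible} stability. For unitarily invariant norms such as the normalized Hilbert--Schmidt norm there are theorems for amenable groups \cite{GH17,DOT19}. For permutations there are theorems for amenable groups and for $\SL_d(\Z)$, $d\ge3$ \cite{BC23}.

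Our main result, Theorem \ref{thm:main}, solves the groupoid problem for every irreducible probability-preserving action of a simply connected semisimple group $G$ of rank at least two, over arbitrary local fields. Let $\tilde G$ be obtained from $G$ by replacing each factor of Hermitian type with its universal cover. Then every finite-dimensional almost representation of defect $r$ is within $Cr$ of a representation of the groupoid of $\tilde G$. The theorem applies to bounded almost representations on Banach spaces, as in \cite{dlHK77,Tre24}, and in flexible form to all unitarily invariant norms. The constant $C$ depends neither on the dimension, nor on the norm, nor on the action. After the preliminaries of section \ref{sec:reps}, the proof occupies sections \ref{sec:solvable}--\ref{sec:main}.

Section \ref{sec:lattices} turns to lattices. Theorem \ref{thm:lattice} describes all their finite-dimensional almost representations. Corollary \ref{cor:ulam} deduces that $\Gamma$ is Ulam stable if and only if the kernel of $\tilde G\to G$ has finite image in the profinite completion of the preimage of $\Gamma$. The condition is empty when $G$ has no Hermitian factor. Otherwise it is the failure of residual finiteness that Deligne \cite{Del78} derived from the congruence subgroup property; we do not decide whether it always holds. Theorem \ref{thm:perm} establishes flexible uniform stability in permutations with no condition at all.

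A word on the origin of the ideas. We first correct the almost representation on each of finitely many solvable subgroups of $G$, one for each Weyl chamber. For this we adapt the recursive averaging formula of \cite{Tre24} and the dilation argument of De~Chiffre, Ozawa and Thom \cite{DOT19}. Inducing from $\Gamma$ to $G$ and exploiting amenable subgroups together with the Mautner phenomenon is also the strategy of \cite{BM02,GLMR23}. The difference is that we never linearize the problem on $G$. Once our exact local solutions are made to agree on a split torus, they agree \emph{exactly} on all root groups, and the rest is algebra. That algebra is a version of Steinberg's argument on central extensions \cite{Ste68,Deo78}. Damjanovi\'c and Katok \cite{DK05} used generators and relations in a similar spirit to prove rigidity of H\"older cocycles. The relevance of Deligne's extensions to stability has been observed before; see \cite{DGLT20,GLMR23}.

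\section{Representations of transformation groupoids}\label{sec:reps}

This section fixes notation and lists the standard facts that we use.

\paragraph*{Semisimple groups.}
Throughout, $G$ is a finite product of groups $G_i=\mathbf G_i(k_i)$, where $k_i$ is a local field and $\mathbf G_i$ is a connected, simply connected, absolutely almost simple, isotropic $k_i$-group. We assume that \emph{the sum of the $k_i$-ranks is at least two}. Choose maximal split tori in the factors. Let $S\subset G$ be the product of their groups of rational points, and $N$ the corresponding product for their normalizers. Let $\Phi$ be the disjoint union of the systems of indivisible relative roots, and let $U_\alpha\subset G$, $\alpha\in\Phi$, be the root groups. We refer to \cite{BT65} and \cite[Ch.~I]{Mar91} for the following.
\begin{enumerate}
\def\labelenumi{\upshape S\arabic{enumi}.}
\item The $U_\alpha$ generate $G$, and $N$ permutes them through the Weyl group. For each $\alpha$, some $a\in S$ satisfies $a^kua^{-k}\to1$ for all $u\in U_\alpha$. Since the rank is at least two, some $a'\in S$ commutes with $U_\alpha$ and $U_{-\alpha}$ and generates an unbounded subgroup.
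\item For a positive system $\Pi\subset\Phi$, the group $U_\Pi$ generated by the $U_\alpha$, $\alpha\in\Pi$, meets $N$ trivially, and $P_\Pi=SU_\Pi$ is closed and solvable. If $\alpha$ is simple in $\Pi$, the group generated by the $U_\beta$, $\beta\in\Pi\smallsetminus\{\alpha\}$, is normalized by $U_\alpha$ and $U_{-\alpha}$.
\item The group $G_\alpha=\langle U_\alpha,U_{-\alpha}\rangle$ is perfect. The image of $N_\alpha=N\cap G_\alpha$ in the Weyl group is generated by the reflection in $\alpha$, and $G_\alpha=U_\alpha N_\alpha U_\alpha=U_\alpha N_\alpha U_{-\alpha}$.
\item There is $\ell_0$ such that each element of $G$ is a product of $\ell_0$ elements of root groups. Each element of a root group is a commutator in $G$.
\end{enumerate}
For S4, note that compact sets consist of products of bounded length by Baire's theorem. So does the cocompact subgroup of $S$ generated by the coroots of a split subgroup, and the Cartan decomposition gives the first assertion. For the second, take $a$ as in S1 and $v=\prod_{k\ge0}a^kua^{-k}$; then $u=vav^{-1}a^{-1}$. By $\sigma$-compactness, the factorizations in S4 can be chosen in a Borel way.

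\paragraph*{Central extensions.}
Each $G_i$ has a universal topological central extension. For archimedean $k_i$ it is the universal cover, whose kernel is infinite cyclic if $G_i$ is a real group of Hermitian type and finite otherwise. For nonarchimedean $k_i$ the kernel is finite \cite{Moo68,PR84}. The product $\hat G$ of these extensions is perfect, and its universal property reads as follows: \emph{a Borel $2$-cocycle on $G$ with values in a second countable abelian Lie group becomes the coboundary of a Borel function on $\hat G$.}

Let $\tilde G$ be obtained from $G$ by passing to the universal cover in the Hermitian factors only. The kernel of $\hat G\to\tilde G$ is finite. The kernel $Z$ of $\tilde G\to G$ is isomorphic to $\Z^m$, where $m$ is the number of Hermitian factors. For $\tilde g$ in $\tilde G$ or $\hat G$, we write $g$ for its image in $G$ and $\cl(\tilde g)$ for its commutator length in that group. Using S4, we fix a Borel section
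\[
 s:G\longrightarrow\tilde G,\qquad \cl(s(g))\le\ell_0 .
\]
For each $\ell$, only finitely many $z\in Z$ have $\cl(z)\le\ell$, because the universal cover of a Hermitian factor is defined by a bounded cocycle \cite{GW78,Dup79}.

\paragraph*{Groupoids and their representations.}
Let $G$ act on a standard probability space $X$, preserving the measure. We always assume that the action is \emph{irreducible}, meaning that every $G_i$ is ergodic. Then every unbounded subgroup of $G$ is ergodic \cite{HM79}. The transformation groupoid $G\times X\rightrightarrows X$ has an arrow $(g,x)$ from $x$ to $gx$.

Let $\A$ be a finite-dimensional real or complex unital algebra with a submultiplicative norm $\norm{\cdot}$. Write $\abs{a}$ for the larger of the operator norms of left and right multiplication by $a$, so that $\abs a\le\norm a$ and $\abs1=1$. For the endomorphisms of a Banach space, with the operator norm, $\abs a=\norm a$. For a Schatten norm on matrices, $\abs a$ is the usual operator norm.

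For $g\in G$ let $\B_g$ be a copy of $L^\infty(X;\A)$, thought of as bundle maps covering $g$. The product $\B_g\times\B_h\to\B_{gh}$ is $(FF')(x)=F(hx)F'(x)$. We write $\norm F$ and $\abs F$ for the essential suprema, and $\norm F_1$ for $\int\norm{F(x)}\,dx$. Since the measure is invariant,
\begin{equation}\label{eq:ideal}
 \norm{FF'F''}\le\abs F\,\norm{F'}\,\abs{F''},\qquad
 \norm{FF'F''}_1\le\abs F\,\norm{F'}_1\abs{F''}.
\end{equation}
With the same product, the pairs $(g,F)$, where $F:X\to\A^\times$ is measurable and taken modulo null sets, form a Polish group $\mathcal G$ under convergence in measure.

Let $L$ be a closed subgroup of $G$, or one of $\tilde G$, $\hat G$. A \emph{representation of $L$ over $X$} is a continuous homomorphism $R:L\to\mathcal G$ lifting the map $L\to G$. It is the same thing as a measurable representation of the groupoid $L\times X\rightrightarrows X$. We call it \emph{bounded} if $\sup_g\abs{R(g)}<\infty$. Recall that Borel homomorphisms $L\to\mathcal G$ are continuous, and that a Borel map which is multiplicative on almost all pairs agrees almost everywhere with such a homomorphism \cite[App.~B]{Zim84}.

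\begin{defn}\label{defn:almost}
An \emph{almost representation} with \emph{bound} $b\ge1$ and \emph{defect} $r$ is a Borel map $T:G\times X\to\A^\times$ such that the elements $T(g)=T(g,\cdot)\in\B_g$ satisfy
\[
 \abs{T(g)}\le b,\quad\abs{T(g)^{-1}}\le b,\quad \norm{T(gh)-T(g)T(h)}\le r\qquad\text{for all }g,h\in G.
\]
A \emph{unitary almost representation} with defect $r$ is a Borel map $T:G\times X\to\GU(n)$ satisfying the last inequality for a given unitarily invariant norm on $M_n(\C)$, which need not be submultiplicative. In that case we put $b=1$.
\end{defn}

We write $F\approx F'$ if $\norm{F-F'}\le Cr$, where $C$ depends only on $G$, on $b$, and on a bound $\ell$ for commutator lengths when one is in force. For example, $T(1)\approx1$ and $T(g^{-1})\approx T(g)^{-1}$.

\paragraph*{Unitarily invariant norms.}
We extend a unitarily invariant norm on $M_n(\C)$ to operators $F$ between arbitrary Hilbert spaces by setting $\norm F=\sup\norm{YFY'}$, over all contractions $Y$ into $\C^n$ and $Y'$ out of $\C^n$. The extension depends only on the first $n$ singular values. It is monotone on positive operators, it does not increase under multiplication by contractions, and
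\[
 \norm{F^*F}=\norm{FF^*},\qquad \norm{F^*UF}\le\norm{F^*F}\quad\text{for unitary }U;
\]
see \cite[Ch.~IV]{Bha97}. For measurable fields of operators over $X$ we again take essential suprema. The resulting balls are convex and weak$^*$ closed.

A field of contractions $J$ is \emph{nearly unitary} if $J^*J\approx1$ and $JJ^*\approx1$. The partial isometry $J'$ in its polar decomposition is then nearly unitary too, and $\norm{J'-J}\le\norm{1-J^*J}$, so that $J'\approx J$.

\section{Almost representations of solvable subgroups}\label{sec:solvable}

In this section $P$ is one of the groups $P_\Pi$. It acts ergodically on $X$. Since it is amenable, there are probability densities $m_j$ on $P$, with respect to left Haar measure, such that $\int\abs{m_j(g^{-1}h)-m_j(h)}\,dh\to0$ uniformly for $g$ in compact sets. They take the place of the normalizing function of a proper groupoid in \cite[\S3]{Tre24}.

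\begin{lem}\label{lem:average}
Let $T$ be an almost representation with bound $b$ and defect $r\le1/(16b^2)$. There is a representation $R$ of $P$ over $X$ with $\abs{R(g)}\le4b^2$ and $R(g)\approx T(g)$ for all $g\in P$.
\end{lem}

\begin{proof}
Put $B=2b$. Suppose that $T'\in L^\infty(P\times X;\A)$ satisfies $\abs{T'(g)^{\pm1}}\le B$ almost everywhere, and that $\Delta(g,h)=T'(gh)-T'(g)T'(h)$ has norm at most $r'$ almost everywhere. Set
\[
 \beta_h(g)=T'(gh)T'(h)^{-1}-T'(g)=\Delta(g,h)T'(h)^{-1}\in\B_g .
\]
Then $\norm{\beta_h(g)}\le Br'$. Expanding the identity $(T'+\beta_h)(g_1g_2)=(T'+\beta_{g_2h})(g_1)\,(T'+\beta_h)(g_2)$ gives
\begin{equation}\label{eq:quadratic}
 \Delta(g_1,g_2)+\beta_h(g_1g_2)-\beta_{g_2h}(g_1)T'(g_2)-T'(g_1)\beta_h(g_2)=\beta_{g_2h}(g_1)\beta_h(g_2).
\end{equation}
Let $\beta$ be a weak$^*$ cluster point of $\beta^j=\int\beta_h\,m_j(h)\,dh$ in $L^\infty(P\times X;\A)$. Integrate \eqref{eq:quadratic} against $m_j$. The right side has norm at most $B^2r'^2$. The integral of $\beta_{g_2h}(g_1)$ differs from $\beta^j(g_1)$ by an amount tending to zero, uniformly for $g_2$ in compact sets. The expression
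\[
 \Delta(g_1,g_2)+\beta(g_1g_2)-\beta(g_1)T'(g_2)-T'(g_1)\beta(g_2)
\]
is a weak$^*$ continuous affine function of $\beta$ with values in $L^\infty(P\times P\times X;\A)$. It therefore has norm at most $B^2r'^2$ almost everywhere. Subtracting $\beta(g_1)\beta(g_2)$, we see that $T'+\beta$ has defect at most $2B^2r'^2$ almost everywhere. Moreover $\norm\beta\le Br'$.

Iterate this step, starting from $T$. Since $2B^2r\le1/2$, the bound on the defect is at least halved each time, so the corrections add up to at most $4br\le1/(4b)$. By the Neumann series all iterates and their inverses remain bounded by $B$, which justifies the iteration. The limit is multiplicative on almost all pairs, and so agrees almost everywhere with a representation $R$. For almost all $g$ we have $\abs{R(g)}\le B$ and $\norm{R(g)-T(g)}\le4br$. Every element of $P$ is a product of two such $g$. Since the defect inequality for $T$ holds for all pairs, the lemma follows.
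\end{proof}

The estimates in the next proof are a fiberwise version of those in \cite{DOT19}.

\begin{lem}\label{lem:dilate}
Let $T$ be a unitary almost representation of dimension $n$. There are a unitary representation $R$ of $P$ over $X$, of dimension $n'\le2n$, and a nearly unitary field $J(x):\C^n\to\C^{n'}$ such that $R(g)J\approx JT(g)$ for all $g\in P$.
\end{lem}

\begin{proof}
We may take $X$ compact metrizable and the action continuous \cite[2.1.19]{Zim84}. Regard $T(g)$ as a unitary operator on $\mathcal H_0=L^2(X;\C^n)$. On $L^2(P;\mathcal H_0)$ we have the regular covariant representation of $(C(X),P)$,
\[
 (\lambda(g)\eta)(h)=\eta(g^{-1}h),\qquad(\lambda(f)\eta)(h)=f(h\,\cdot\,)\,\eta(h).
\]
The isometries $(V_j\xi)(h)=m_j(h)^{1/2}T(h)^*\xi$ are $C(X)$-linear, and
\[
 \psi_j(g):=V_j^*\lambda(g)V_j=\int m_j(h)^{1/2}m_j(g^{-1}h)^{1/2}\,T(h)T(g^{-1}h)^*\,dh .
\]
Hence $\norm{\psi_j(g)-c_j(g)T(g)}\le r$, with scalars $c_j(g)\to1$ uniformly on compact sets.

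Take a pointwise weak$^*$ cluster point of the completely positive contractions $V_j^*\lambda(\cdot)V_j$ on $C(X)\rtimes P$. Its minimal Stinespring dilation consists of a covariant representation $\pi$ on a separable Hilbert space $\mathcal H$ and a contraction $V:\mathcal H_0\to\mathcal H$. The cluster point is a $C(X)$-bimodule map, so $V$ is $C(X)$-linear by minimality. The subspaces $\pi(g)V\mathcal H_0$ span a dense subspace, so the spectral measure of $\pi|C(X)$ is absolutely continuous. Thus $\mathcal H$ is the space of square-integrable sections of a measurable Hilbert bundle over $X$, and $V$ and $\pi(g)$ are bundle maps. The function $\psi(g)=V^*\pi(g)V$ is a weak$^*$ cluster point of the $\psi_j$ in $L^\infty(P\times X;M_n(\C))$. Consequently $\norm{\psi(g)-T(g)}\le r$ for almost all $g$.

Let $A$ be a weak$^*$ cluster point of the fields $\int\pi(g)VV^*\pi(g)^*m_j(g)\,dg$. It commutes with $\pi(P)$ and satisfies $0\le A\le1$ and $\tr A(x)\le n$. Since $V^*AV$ is a limit of averages of $\psi(g)\psi(g)^*$,
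\[
 \norm{V^*(1-A)V}\le\norm{1-V^*AV}\le2r .
\]
The field $A-A^2$ is a limit of averages of conjugates of $(1-A)^{1/2}VV^*(1-A)^{1/2}$, so $\norm{A-A^2}\le2r$. The spectral projection $p$ of $A$ for $[1/2,1]$ therefore satisfies $\norm{A-p}\le4r$. It is invariant, of constant rank $n'\le2n$. Trivialize its range measurably, let $R$ be the restriction of $\pi$ to it, and put $J=pV$.

We have $\norm{V^*(1-p)V}\le\norm{1-J^*J}\le6r$. Since $\psi(g)-J^*R(g)J=V^*(1-p)\pi(g)(1-p)V$, the contraction $\psi'(g)=J^*R(g)J$ is within $7r$ of $T(g)$ for almost all $g$. Put $Q=p-JJ^*\ge0$. For those $g$,
\[
 \norm{Q^{1/2}\pi(g)VV^*\pi(g)^*Q^{1/2}}=\norm{V^*\pi(g)^*Q\pi(g)V}=\norm{J^*J-\psi'(g)^*\psi'(g)}\le14r .
\]
Averaging gives $\norm{Q^{1/2}AQ^{1/2}}\le14r$, whence $\norm Q=\norm{Q^{1/2}pQ^{1/2}}\le18r$. So $J$ is nearly unitary. Finally,
\[
 R(g)J-JT(g)=QR(g)J+J(\psi'(g)-T(g))
\]
has norm at most $25r$ for almost all $g$. We pass to all $g$ by taking products of two elements.
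\end{proof}

\section{The gluing theorem}\label{sec:glue}

The previous section provides one representation for each positive system. We now show that such representations fit together as soon as they agree on $S$. Nothing in this section is approximate.

\begin{thm}\label{thm:glue}
For each positive system $\Pi$ let $R_\Pi$ be a bounded representation of $P_\Pi$ over $X$, with values in $\A$. Suppose that all the $R_\Pi$ have the same restriction to $S$. Then:
\begin{enumerate}
\def\labelenumi{\upshape(\roman{enumi})}
\item For $u\in U_\alpha$, the element $\dot u=R_\Pi(u)$ is the same for all $\Pi\ni\alpha$.
\item The subgroup $H\subset\mathcal G$ generated by these elements is a central extension of $G$.
\item There is a representation $R$ of $\hat G$ over $X$, with values in $H$, such that $R([\tilde g,\tilde h])=[\dot g,\dot h]$ for all $\tilde g,\tilde h\in\hat G$ and all $\dot g,\dot h\in H$ lying over $g,h$.
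\end{enumerate}
\end{thm}

\subsection*{Proof of the gluing theorem}

We need two lemmas, the first of which is a form of the Mautner phenomenon.

\begin{lem}\label{lem:contract}
Let $R$ and $R'$ be bounded representations of $SU_\alpha$ over $X$.
\begin{enumerate}
\def\labelenumi{\upshape(\alph{enumi})}
\item If they agree on $S$, they are equal.
\item If the $R(S)$-conjugates of $F\in\B_1$ span a finite-dimensional space, then $F$ commutes with $R(U_\alpha)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u\in U_\alpha$, choose $a\in S$ with $u_k=a^kua^{-k}\to1$, and let $B$ be a bound for $R$. In case (a), \eqref{eq:ideal} gives
\[
 \norm{R(u)R'(u)^{-1}-1}_1\le B^2\norm{R(u_k)R'(u_k)^{-1}-1}_1 .
\]
The functions on the right are uniformly bounded and tend to zero in measure. So the left side vanishes. In case (b), put $F_k=R(a^k)FR(a^{-k})$. Then
\[
 \norm{R(u)FR(u)^{-1}-F}_1\le B^2\norm{R(u_k)F_kR(u_k)^{-1}-F_k}_1 .
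\]
For each fixed $E\in\B_1$ we have $\norm{R(u_k)ER(u_k)^{-1}-E}_1\to0$, again by bounded convergence. The $F_k$ are combinations of finitely many such $E$ with bounded coefficients, so the right side tends to zero.
\end{proof}

\begin{lem}\label{lem:finite}
If $(g,E)\in\mathcal G$ and $g$ is ergodic on $X$, the elements of $\B_1$ commuting with $(g,E)$ form a space of dimension at most $\dim\A$.
\end{lem}

\begin{proof}
Such elements satisfy $F(gx)=E(x)F(x)E(x)^{-1}$. Given finitely many of them, the space of linear relations among their values at $x$ is a $g$-invariant measurable function of $x$, hence essentially constant. It is nonzero if there are more than $\dim\A$ of them.
\end{proof}

Assertion (i) of the theorem is Lemma \ref{lem:contract}(a). Write $\dot U_\alpha$ for the lifted root groups and $R_0$ for the common representation of $S$. For each $\Pi$, the $\dot U_\alpha$ with $\alpha\in\Pi$ generate $R_\Pi(U_\Pi)$, which maps isomorphically onto $U_\Pi$. By S1, $H$ maps onto $G$. Let $D\subset\B_1$ be the algebra of elements commuting with $H$; it is finite-dimensional by Lemma \ref{lem:finite}. The group $Z_0=H\cap D$ is central in $H$ and lies over $1\in G$. We use bars for images in $\bar H=H/Z_0$, and we proceed in four steps.

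\medskip\noindent\emph{Step 1: the group $\bar G_\alpha=\langle\bar U_\alpha,\bar U_{-\alpha}\rangle$ maps isomorphically onto $G_\alpha$.}
Take $a'\in S$ as in S1. It is ergodic on $X$, so the commutant $D'$ of $R_0(a')$ in $\B_1$ is finite-dimensional. Since $S$ is abelian, $D'$ is stable under conjugation by $R_0(S)$. Lemma \ref{lem:contract}(b), applied to every root, gives $D'\subset D$. Now $R_0(a')$ commutes with $\dot U_\alpha$ and $\dot U_{-\alpha}$. An element of $\langle\dot U_\alpha,\dot U_{-\alpha}\rangle$ lying over $1$ therefore belongs to $D'$, and hence to $Z_0$.

\medskip\noindent\emph{Step 2: lifts of $N_\alpha$ permute the root groups.}
Let $\bar N_\alpha\subset\bar G_\alpha$ correspond to $N_\alpha$, and let $\bar N$ be generated by all the $\bar N_\alpha$. We claim that
\begin{equation}\label{eq:weyl}
 \bar w\,\bar U_\beta\,\bar w^{-1}=\bar U_{w\beta}\qquad(\bar w\in\bar N,\ \beta\in\Phi),
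\end{equation}
where $w\in N$ is the image of $\bar w$. We may assume $\bar w\in\bar N_\alpha$. If $\beta=\pm\alpha$, use Step 1. Otherwise choose a positive system $\Pi\ni\beta$ in which $\alpha$ is simple, by taking a chamber adjacent to a generic point of the wall of $\alpha$ at which $\beta$ is positive. The set $\Pi\smallsetminus\{\alpha\}$ lies both in $\Pi$ and in the reflected system, which contains $-\alpha$. By S2, the group $\bar U'$ generated by the $\bar U_{\beta'}$, $\beta'\in\Pi\smallsetminus\{\alpha\}$, is thus normalized by $\bar G_\alpha$. It contains both sides of \eqref{eq:weyl} and it injects into $G$, where the equality holds.

\medskip\noindent\emph{Step 3: centrality.}
Fix $\Pi$ and let $\bar U$ be the image of $R_\Pi(U_\Pi)$. Let $\alpha$ be simple in $\Pi$, with $\bar U'$ as above, and let $\bar w\in\bar N$. Choose the sign for which $\pm w^{-1}\alpha\in\Pi$. By S3 and Steps 1 and 2,
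\[
 \bar G_\alpha\bar U\bar w\bar U=\bar U'\bar G_\alpha\bar w\bar U
 =\bar U'\bar U_\alpha\bar N_\alpha\bar U_{\pm\alpha}\bar w\bar U\subset\bar U\bar N\bar U .
\]
The $\bar G_\alpha$ with $\alpha$ simple generate $\bar H$, by \eqref{eq:weyl}. Hence $\bar H=\bar U\bar N\bar U$.

Suppose that $\bar u\bar w\bar u'$ lies over $1$. Then $w\in N\cap U_\Pi$, so $w=1$ and $\bar u'=\bar u^{-1}$. By \eqref{eq:weyl}, $\bar w$ normalizes each $\bar U_\beta$. Since $\bar U_\beta$ injects into $G$, it centralizes $\bar U_\beta$. Thus the kernel of $\bar H\to G$ is central in $\bar H$.

Now let $k\in H$ lie over $1$. By what we have just shown, $h\mapsto[k,h]$ takes values in $Z_0$. It is therefore a homomorphism, and it factors through $\bar H$. But $\bar H$ is generated by the perfect groups $\bar G_\alpha$, while $Z_0$ is abelian. So $k$ is central in $H$, which proves (ii).

\medskip\noindent\emph{Step 4: the representation.}
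By S4 there is a Borel section $g\mapsto\dot g\in H$. By (ii), the multiplier $\sigma(g,h)$, defined as $\dot g\dot h$ times the inverse of the chosen lift of $gh$, lies in $H\cap D$, hence in the center of $D$. It is thus a Borel $2$-cocycle with values in the abelian Lie group of units of that center. The universal property of $\hat G$ provides a Borel function $c$ on $\hat G$, with values in the same group, such that $R(\tilde g)=c(\tilde g)\dot g$ is a homomorphism. Being Borel, it is continuous. Central factors cancel in commutators, which gives the formula in (iii). Since $\hat G$ is perfect, $R$ takes values in $H$. \qed

\section{The almost representation theorem}\label{sec:main}

We can now state and prove the main result.

\begin{thm}\label{thm:main}
Let $G$ act irreducibly on the probability space $X$, preserving the measure.
\begin{enumerate}
\def\labelenumi{\upshape(\alph{enumi})}
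\item Let $T:G\times X\to\A^\times$ be an almost representation with bound $b$ and defect $r\le r_0$. There is a representation $R$ of $\tilde G$ over $X$, with values in $\A$, such that, for every $\ell$,
\[
 \norm{R(\tilde g)-T(g)}\le Cr\qquad\text{whenever }\cl(\tilde g)\le\ell .
\]
\item Let $T:G\times X\to\GU(n)$ be a unitary almost representation with defect $r$, for any unitarily invariant norm. There are a unitary representation $R$ of $\tilde G$ over $X$, of dimension $n'\le2n$, and a field of partial isometries $J(x):\C^n\to\C^{n'}$ such that, for every $\ell$,
\[
 \norm{1-J^*J},\ \ \norm{1-JJ^*},\ \ \norm{R(\tilde g)J-JT(g)}\ \le\ Cr\qquad\text{whenever }\cl(\tilde g)\le\ell .
\]
\end{enumerate}
Here $r_0>0$ depends only on $G$ and $b$, and $C$ depends only on $G$, $b$ and $\ell$. In particular, the estimates hold for $\tilde g=s(g)$, uniformly in $g\in G$.
\end{thm}

\begin{rmks*}
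If $G$ has no Hermitian factor, then $\tilde G=G$, and $T$ is uniformly close to a representation of its own groupoid. In general $R\circ s$ is a projective representation whose multiplier is central and takes finitely many values, all within $Cr$ of $1$.

If the norm in (b) is submultiplicative, as the operator and Schatten norms are, every nonzero projection has norm at least one. Then $J$ is unitary as soon as $Cr<1$, and we may take $J=1$. For the normalized Hilbert--Schmidt norm $(\frac1n\tr F^*F)^{1/2}$ we get $\abs{n'-n}\le C^2r^2n$.
\end{rmks*}

\subsection*{Proof of the almost representation theorem}

Apply Lemma \ref{lem:average} in case (a), or Lemma \ref{lem:dilate} in case (b), to each of the finitely many $P_\Pi$. We obtain representations $R_\Pi$ and fields $J_\Pi$ with $R_\Pi(g)J_\Pi\approx J_\Pi T(g)$, where $J_\Pi=1$ in case (a). Single out one of these pairs and call it $(R_0,J_0)$. We first make the $R_\Pi$ agree on $S$.

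Put $I'=1$ in case (a) and $I'=J_\Pi J_0^*$ in case (b). Then $R_\Pi(a)I'R_0(a)^{-1}\approx I'$ for all $a\in S$. By the Markov--Kakutani theorem, the weak$^*$ closed convex hull of these fields contains a field $I_\Pi\approx I'$ with
\[
 R_\Pi(a)I_\Pi=I_\Pi R_0(a)\qquad(a\in S).
\]
In case (a), $\abs{I_\Pi-1}\le1/2$ for small $r_0$. We replace $R_\Pi$ by $I_\Pi^{-1}R_\Pi I_\Pi$ and put $J=1$.

In case (b), $I_\Pi$ is nearly unitary. Its polar part $v_\Pi\approx I_\Pi$ is nearly unitary and also intertwines the two representations of $S$. Let $p$ be the projection onto the intersection of the initial spaces of all the $v_\Pi$. It commutes with $R_0(S)$, and so has constant rank. The norm of a projection is a monotone subadditive function of its rank, so
\[
 \norm{1-p}\le\sum\nolimits_\Pi\norm{1-v_\Pi^*v_\Pi}
\]
and $p\approx1$. The projection $v_\Pi pv_\Pi^*$ commutes with $R_\Pi(S)$. By Lemma \ref{lem:contract}(b) it commutes with all of $R_\Pi(P_\Pi)$. We may therefore replace $R_\Pi$ by the unitary representation $v_\Pi^*R_\Pi v_\Pi$ on the range of $p$, which we trivialize. Put $J=pJ_0$. It is nearly unitary, and $v_\Pi J\approx J_\Pi J_0^*J_0\approx J_\Pi$.

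In both cases the new $R_\Pi$ agree on $S$, they are bounded in terms of $b$, and
\[
 R_\Pi(g)J\approx JT(g)\qquad(g\in P_\Pi).
\]
Apply Theorem \ref{thm:glue}, using the operator norm on matrices in case (b). Write $g\in G$ as a product of $\ell_0$ root elements, and let $\dot g\in H$ be the product of their lifts. Then $\dot g^{\pm1}$ is bounded in terms of $G$ and $b$, and $\dot g^{\pm1}J\approx JT(g^{\pm1})$. By Theorem \ref{thm:glue}(iii), the representation $R$ of $\hat G$ satisfies
\begin{equation}\label{eq:close}
 R(\tilde g)J\approx JT(g)\qquad\text{whenever }\cl(\tilde g)\le\ell .
\end{equation}
In case (b) it is unitary, because $H$ consists of unitaries.

It remains to descend to $\tilde G$. The kernel of $\hat G\to\tilde G$ is finite and central, and \eqref{eq:close} gives $R(z)\approx1$ for each of its elements $z$. The average $e$ of these $R(z)$ commutes with $R$ and satisfies $e\approx1$ and $R(z)e=e$. In case (a), $e$ is invertible for small $r_0$, so every $R(z)$ equals $1$. In case (b), $e$ is an invariant projection; we restrict $R$ to its range and replace $J$ by the polar part of $eJ$. In both cases $R$ now factors through $\tilde G$. A product of $\ell$ commutators in $\tilde G$ lifts to such a product in $\hat G$, so \eqref{eq:close} is the required estimate. \qed

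\section{Uniform stability of lattices}\label{sec:lattices}

Let $\Gamma\subset G$ be a lattice, cocompact or not, which is \emph{irreducible} in the sense that the action on $G/\Gamma$ is. This is automatic when $G$ has a single factor. Let $\tilde\Gamma$ be its preimage in $\tilde G$. Commutator lengths are still computed in $\tilde G$. The bound and the defect of a map on $\Gamma$ are defined as in Definition \ref{defn:almost}.

\begin{thm}\label{thm:lattice}
With constants $r_0=r_0(G,b)>0$ and $C=C(G,b,\ell)$, the following hold.
\begin{enumerate}
\def\labelenumi{\upshape(\alph{enumi})}
\item For each $\varphi:\Gamma\to\A^\times$ with bound $b$ and defect $r\le r_0$, there is a homomorphism $\rho:\tilde\Gamma\to\A^\times$ such that $\norm{\rho(\tilde\gamma)-\varphi(\gamma)}\le Cr$ whenever $\cl(\tilde\gamma)\le\ell$.
\item For each $\varphi:\Gamma\to\GU(n)$ with defect $r$ in a unitarily invariant norm, there are a homomorphism $\rho:\tilde\Gamma\to\GU(n')$, $n'\le2n$, and a partial isometry $J:\C^n\to\C^{n'}$ such that $\norm{1-J^*J}$, $\norm{1-JJ^*}$ and $\norm{\rho(\tilde\gamma)J-J\varphi(\gamma)}$ are at most $Cr$ whenever $\cl(\tilde\gamma)\le\ell$.
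\end{enumerate}
In particular, the estimates hold for $\tilde\gamma=s(\gamma)$, uniformly in $\gamma\in\Gamma$.
\end{thm}

\begin{proof}
Let $X=G/\Gamma=\tilde G/\tilde\Gamma$. Choose a Borel map $q:G\to\Gamma$ with $q(g\gamma)=q(g)\gamma$, and put
\[
 T(g,h\Gamma)=\varphi\bigl(q(gh)q(h)^{-1}\bigr).
\]
This has the same bound and defect as $\varphi$. Take $R$ and $J$ from Theorem \ref{thm:main}, with $J=1$ in case (a). By Mackey's description of cocycles over transitive actions \cite[\S4.2]{Zim84}, there are a homomorphism $\rho$ on $\tilde\Gamma$ and a Borel map $F$ on $\tilde G$, both with values in $\A^\times$, respectively $\GU(n')$, such that
\[
 F(\tilde h\tilde\gamma)=F(\tilde h)\rho(\tilde\gamma),\qquad R(\tilde g)(h\Gamma)=F(\tilde g\tilde h)F(\tilde h)^{-1},
\]
the latter for each $\tilde g$ and almost all $\tilde h$. By Fubini's theorem we can fix $\tilde h$ with $q(h)=1$ such that the estimates of Theorem \ref{thm:main}, and the resulting bounds on $R(\tilde g)^{\pm1}$, hold at the point $h\Gamma$ for almost all $\tilde g$. Multiplying $F$ on the right by a constant and conjugating $\rho$, we arrange that $F(\tilde h)=1$. Put $J_0=J(h\Gamma)$. For almost all $\tilde g$ of bounded commutator length we then have
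\begin{equation}\label{eq:descend}
 F(\tilde g\tilde h)J_0\approx J(gh\Gamma)\,\varphi(q(gh)).
\end{equation}

Let $\cl(\tilde\gamma)\le\ell$. The set $s(G)$ has positive measure, so we can choose $\tilde g$ in it such that \eqref{eq:descend} holds both for $\tilde g$ and for $\tilde g\tilde h\tilde\gamma\tilde h^{-1}$. The latter element has commutator length at most $\ell_0+\ell$. Therefore
\begin{align*}
 F(\tilde g\tilde h)\rho(\tilde\gamma)J_0&\approx J(gh\Gamma)\,\varphi(q(gh)\gamma)\\
 &\approx J(gh\Gamma)\,\varphi(q(gh))\varphi(\gamma)\approx F(\tilde g\tilde h)J_0\varphi(\gamma).
\end{align*}
The inverse of $F(\tilde g\tilde h)=R(\tilde g)(h\Gamma)$ is bounded in terms of $G$ and $b$. Hence $\rho(\tilde\gamma)J_0\approx J_0\varphi(\gamma)$.
\end{proof}

We say that $\Gamma$ is \emph{flexibly uniformly Hilbert--Schmidt stable} if for every $\delta>0$ there is $r>0$ with the following property. For each $\varphi:\Gamma\to\GU(n)$ of defect $r$ in the normalized Hilbert--Schmidt norm, there are a finite-dimensional unitary representation $\pi$ of $\Gamma$ and a partial isometry $J$ such that $\norm{1-J^*J}$, $\norm{1-JJ^*}$ and $\sup_\gamma\norm{\pi(\gamma)J-J\varphi(\gamma)}$ are at most $\delta$.

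\begin{cor}\label{cor:ulam}
The following are equivalent, and they hold if $G$ has no Hermitian factor.
\begin{enumerate}
\def\labelenumi{\upshape(\roman{enumi})}
\item The image of $Z$ in the profinite completion of $\tilde\Gamma$ is finite.
\item In both parts of Theorem \ref{thm:lattice}, $\rho$ can be taken to be a representation of $\Gamma$, the constants being allowed to depend on $\Gamma$.
\item $\Gamma$ is Ulam stable.
\item $\Gamma$ is flexibly uniformly Hilbert--Schmidt stable.
\end{enumerate}
\end{cor}

The proof uses a lemma that we shall need again for permutations.

\begin{lem}\label{lem:center}
Let $\pi$ be a unitary representation of $\tilde\Gamma$. Suppose that a vector $v$ is moved by at most $\delta$ by every $\tilde\gamma$ with $\cl(\tilde\gamma)\le2\ell_0+1$. Then it is moved by at most $(2m+1)\delta$ by every element of $\tilde\Gamma$.
\end{lem}

\begin{proof}
Choose a Borel section $\tau$ of $\tilde G\to X=\tilde G/\tilde\Gamma$ with values in $s(G)$. The induced representation of $\tilde G$ acts on square-integrable vector-valued functions on $X$ by
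\[
 (\tilde g\xi)(gx)=\pi\bigl(\tau(gx)^{-1}\tilde g\,\tau(x)\bigr)\xi(x).
\]
Every commutator in $\tilde G$ moves the constant function $v$ by at most $\delta$. In a Hermitian factor $\tilde G_i$, let $a_t$ be the one-parameter group generated by the semisimple element of an $\mathfrak{sl}_2$-triple. Since $a_{t/2}$ is conjugate to its inverse, $a_t$ is a commutator. The element of least norm in the closed convex hull of $\{a_tv\}$ is thus an $a_t$-fixed vector within $\delta$ of $v$. By Mautner's lemma it is fixed by the subgroups that $a_t$ contracts or expands, and these generate $\tilde G_i$. So $\tilde G_i$ moves $v$ by at most $2\delta$, and $Z$ moves it by at most $2m\delta$. Finally, $z\in Z$ acts on the constant function as $\pi(z)$, and $\tilde\Gamma=Z\,s(\Gamma)$.
\end{proof}

\begin{proof}[Proof of the corollary]
If $m=0$, then (i) is trivial and (ii) is Theorem \ref{thm:lattice}. In general, assume (i). The group $\tilde\Gamma$ is finitely generated, since $\Gamma$ is \cite[Ch.~IX]{Mar91}. Its linear images are therefore residually finite, by Mal'cev's theorem. So one subgroup of finite index in $Z$ lies in the kernel of every $\rho$. Applying Theorem \ref{thm:lattice} to fixed coset representatives, we see that $\rho(Z)$ is a finite group all of whose elements are within a constant times $r$ of $1$. Averaging over it, as at the end of section \ref{sec:main}, gives (ii). Clearly (ii) implies (iv), and it implies (iii) by the remarks after Theorem \ref{thm:main}.

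Suppose that (i) fails. The characters of $Z$ that factor through its image in some finite quotient of $\tilde\Gamma$ then form an infinite subgroup of a torus. Choose nontrivial ones $\chi_j\to1$. Induction in the finite quotients gives finite-dimensional unitary representations $\rho_j$ of $\tilde\Gamma$ in which $Z$ acts by $\chi_j$. The elements $s(\gamma)s(\gamma')s(\gamma\gamma')^{-1}$ lie in a finite subset of $Z$, so the defect of $\varphi_j=\rho_j\circ s$ tends to zero in the operator norm.

Fix $\delta=1/(8m+4)$. If (iii) or (iv) held, then for large $j$ there would be a unitary representation $\pi$ of $\Gamma$ and an operator $J$ with $\norm J\ge1/2$ and $\sup_\gamma\norm{\pi(\gamma)J-J\varphi_j(\gamma)}\le\delta$, in the normalized Hilbert--Schmidt norm. Let $\tilde\Gamma$ act on such operators by $J\mapsto\pi(\gamma)J\rho_j(\tilde\gamma)^{-1}$. Elements of commutator length at most $2\ell_0+1$ have the form $z\,s(\gamma)$, with $z$ in a fixed finite set. For large $j$ they therefore move $J$ by at most $2\delta$. Lemma \ref{lem:center} now gives $\abs{\chi_j(z)-1}\le1$ for all $z\in Z$. This forces $\chi_j=1$, a contradiction.
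\end{proof}

\begin{cmts*}
When $G$ has no Hermitian factor, the constants are the same for all its irreducible lattices. This covers, for instance, all lattices in $\SL_3(\R)$, and all irreducible lattices in $\SL_2(\C)\times\SL_2(\C)$ or in $\SL_2(\mathbb Q_p)\times\SL_2(\mathbb Q_{p'})$. Deligne \cite{Del78} proved (i) for $\Sp_{2d}(\Z)$, $d\ge2$, so these groups satisfy (ii)--(iv) as well. His argument depends on the congruence subgroup property. The corollary shows that an arithmetic input of this kind cannot be avoided in the Hermitian case.

None of the standing hypotheses can simply be dropped. Surface groups \cite{Kaz82} and nonabelian free groups are not Ulam stable, nor is any group that maps onto one of them \cite{BOT13}. This gives counterexamples in rank one and among reducible lattices. On infinite-dimensional Hilbert spaces, stability fails for every discrete group containing a nonabelian free group \cite{BOT13}.
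\end{cmts*}

\subsection*{Statement and proof of the permutation theorem}

For almost actions on finite sets the central extension leaves no trace.

\begin{thm}\label{thm:perm}
There is $C=C(G)$ with the following property. Let $\Gamma\subset G$ be an irreducible lattice, and let $\varphi:\Gamma\to\Sym(n)$ be a map such that $\varphi(\gamma\gamma')$ and $\varphi(\gamma)\varphi(\gamma')$ always differ on at most $\varepsilon n$ points. Then $\Gamma$ acts on a set containing $\{1,\dots,n\}$, of cardinality at most $(1+C\varepsilon)n$, in such a way that each $\gamma$ agrees with $\varphi(\gamma)$ on all but at most $C\varepsilon n$ points.
\end{thm}

\begin{proof}
We recover the set from a unitary representation by clustering; compare the treatment of amenable groups in \cite{BC23}. In this proof $\abs{\cdot}$ denotes Hilbert space norms, including the unnormalized Hilbert--Schmidt norm, and implied constants depend only on $G$.

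As a map to permutation matrices, $\varphi$ has defect $\sqrt{2\varepsilon}$ in the normalized Hilbert--Schmidt norm. Fix $\ell\ge2\ell_0+1$ that also bounds the commutator lengths of a basis of $Z$. Theorem \ref{thm:lattice}(b) gives $\rho$ and a partial isometry $J$. The vectors $v_j=Je_j$ satisfy $\sum_j\abs{\langle v,v_j\rangle}^2\le\abs v^2$ for every $v$, and
\begin{equation}\label{eq:vectors}
 \tr(1-J^*J)=O(\varepsilon n),\qquad
 \sum\nolimits_j\abs{\rho(\tilde\gamma)v_j-v_{\varphi(\gamma)j}}^2=O(\varepsilon n)\quad\text{if }\cl(\tilde\gamma)\le\ell .
\end{equation}

Let $K$ be the closure of $\rho(\tilde\Gamma)$, with its Haar probability measure. Put $\theta=\sum_je_j\otimes e_j\otimes\bar e_j$ and $\Theta=(J\otimes J\otimes\bar J)\theta$. Permutation matrices fix $\theta$, and $\abs{(F\otimes1\otimes1)\theta}=\abs F$ for every operator $F$, and likewise in the other two positions. Hence $\tilde\gamma$ moves $\Theta$ by at most $3\abs{\rho(\tilde\gamma)J-J\varphi(\gamma)}$. By \eqref{eq:vectors} and Lemma \ref{lem:center}, $\abs{k\Theta-\Theta}^2=O(\varepsilon n)$ for all $k\in K$. Also $\abs\Theta^2\ge n-3\tr(1-J^*J)$.

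For $v$ in the unit ball put $d(v)=1-\max\{0,\max_i\re\langle v,v_i\rangle\}$. Then
\[
 \sum\nolimits_i\abs{\langle v,v_i\rangle}^2\re\langle v,v_i\rangle\le1-d(v),
\]
and so, for every $k\in K$,
\begin{equation}\label{eq:cluster}
 \sum\nolimits_jd(kv_j)\le n-\re\langle k\Theta,\Theta\rangle=n-\abs\Theta^2+\tfrac12\abs{k\Theta-\Theta}^2=O(\varepsilon n).
\end{equation}
Let $\Omega$ be the $K$-invariant set of all $v$ in the unit ball with $\int d(kv)\,dk<10^{-4}$. By \eqref{eq:cluster}, it contains $v_j$ for all but $O(\varepsilon n)$ indices $j$.

Let $v\in\Omega$. For all $k$ in a set of measure greater than $0.99$ there is an index $i$ with $\re\langle kv,v_i\rangle>0.99$. Then $\abs{kv-v_i}<0.15$, and $\abs{\langle kv,v_{i'}\rangle}<0.15$ for $i'\ne i$. Using one $k$ for two points of $\Omega$, we find that their distance is either less than $0.3$ or greater than $0.84$. The first alternative is thus an invariant equivalence relation on $\Omega$. Its classes form a finite $\tilde\Gamma$-set $Y$. If $v_j\in\Omega$, then $\abs{v_j}^2>0.98$, and hence $\abs{\langle v_j,v_i\rangle}<0.2$ for $i\ne j$. So different indices give different classes.

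We claim that only $O(\varepsilon n)$ classes contain no $v_i$. Choose a representative of each such class. If a representative is at distance less than $0.3$ from some $v_i$, then $v_i\notin\Omega$, and no other representative is that close to $v_i$. This accounts for $O(\varepsilon n)$ classes. Let $v$ be one of the remaining representatives. For all $k$ in a set of measure greater than $0.99$ there is $j$ with $\abs{v-k^{-1}v_j}<0.15$. Then $k^{-1}v_j$ is at distance greater than $0.15$ from every $v_i$, so $d(k^{-1}v_j)\ge0.01$. For fixed $k$, different representatives give different $j$. Integrating \eqref{eq:cluster} over $K$ proves the claim.

Thus $j\mapsto[v_j]$ identifies $\{1,\dots,n\}$ with $Y$, up to $O(\varepsilon n)$ points on either side. By \eqref{eq:vectors}, each $\tilde\gamma$ with $\cl(\tilde\gamma)\le\ell$ acts as $\varphi(\gamma)$ outside $O(\varepsilon n)$ points. Since $\varphi(1)$ moves at most $\varepsilon n$ points, the basis of $Z$ moves only $O(\varepsilon n)$ points of $Y$. The fixed set $Y^Z$ is a $\Gamma$-set. Adjoining to it, as fixed points, the elements of $\{1,\dots,n\}$ that it misses gives the required action.
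\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{BC23} O.~Becker and M.~Chapman, Stability of approximate group actions: uniform and probabilistic, \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem{Bha97} R.~Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{BT65} A.~Borel and J.~Tits, Groupes r\'eductifs, \emph{Publ. Math. IH\'ES} 27 (1965).

\bibitem{BM02} M.~Burger and N.~Monod, Continuous bounded cohomology and applications to rigidity theory, \emph{Geom. Funct. Anal.} 12 (2002).

\bibitem{BOT13} M.~Burger, N.~Ozawa and A.~Thom, On Ulam stability, \emph{Israel J. Math.} 193 (2013).

\bibitem{DK05} D.~Damjanovi\'c and A.~Katok, Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\R^k$ actions, \emph{Discrete Contin. Dyn. Syst.} 13 (2005).

\bibitem{DGLT20} M.~De~Chiffre, L.~Glebsky, A.~Lubotzky and A.~Thom, Stability, cohomology vanishing, and nonapproximable groups, \emph{Forum Math. Sigma} 8 (2020).

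\bibitem{DOT19} M.~De~Chiffre, N.~Ozawa and A.~Thom, Operator algebraic approach to inverse and stability theorems for amenable groups, \emph{Mathematika} 65 (2019).

\bibitem{Del78} P.~Deligne, Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques, \emph{C. R. Acad. Sci. Paris} 287 (1978).

\bibitem{Deo78} V.~V. Deodhar, On central extensions of rational points of algebraic groups, \emph{Amer. J. Math.} 100 (1978).

\bibitem{Dup79} J.~L. Dupont, Bounds for characteristic numbers of flat bundles, in \emph{Algebraic Topology, Aarhus 1978}, Lecture Notes in Math. 763, Springer, 1979.

\bibitem{GLMR23} L.~Glebsky, A.~Lubotzky, N.~Monod and B.~Rangarajan, Asymptotic cohomology and uniform stability for lattices in semisimple groups, arXiv:2301.00476.

\bibitem{GH17} W.~T. Gowers and O.~Hatami, Inverse and stability theorems for approximate representations of finite groups, \emph{Sb. Math.} 208 (2017).

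\bibitem{GW78} A.~Guichardet and D.~Wigner, Sur la cohomologie r\'eelle des groupes de Lie simples r\'eels, \emph{Ann. Sci. \'Ecole Norm. Sup.} 11 (1978).

\bibitem{dlHK77} P.~de~la~Harpe and M.~Karoubi, Repr\'esentations approch\'ees d'un groupe dans une alg\`ebre de Banach, \emph{Manuscripta Math.} 22 (1977).

\bibitem{HM79} R.~Howe and C.~C. Moore, Asymptotic properties of unitary representations, \emph{J. Funct. Anal.} 32 (1979).

\bibitem{Kaz82} D.~Kazhdan, On $\varepsilon$-representations, \emph{Israel J. Math.} 43 (1982).

\bibitem{Mar91} G.~A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{Mon06} N.~Monod, An invitation to bounded cohomology, in \emph{Proceedings of the International Congress of Mathematicians (Madrid, 2006)}, vol.~II.

\bibitem{Moo68} C.~C. Moore, Group extensions of $p$-adic and adelic linear groups, \emph{Publ. Math. IH\'ES} 35 (1968).

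\bibitem{PR84} G.~Prasad and M.~S. Raghunathan, Topological central extensions of semi-simple groups over local fields I, II, \emph{Ann. of Math.} 119 (1984).

\bibitem{Ste68} R.~Steinberg, \emph{Lectures on Chevalley Groups}, Yale University, 1968.

\bibitem{Tre24} G.~Trentinaglia, Almost representations of groupoids on Banach bundles, arXiv:2406.00728.

\bibitem{Zim84} R.~J. Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.

\end{thebibliography}}

\end{document}
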